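\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bbm,enumerate}
\usepackage[round]{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\one}{\mathbbm{1}}

\begin{document}

\title{Minimax regret and oracle inequalities in log-concave density estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known optimal rates for log-concave density estimation on $\R^d$ assume an independent sample from a log-concave density, and the upper bounds have constants that depend on $d$ in an unspecified way. We study the problem for arbitrary data, starting from sequential prediction under logarithmic loss. We first show that the minimax regret with respect to nearly isotropic log-concave densities, over all sequences of length $n$, is of order $n^{1/5}$ when $d=1$ and of order $d\,n^{(d-1)/(d+1)}$ when $d\ge2$ (up to a logarithmic factor when $d=2,3$). The constants in these bounds are universal, provided that $n$ is at least exponential in $d$. Second, we deduce an oracle inequality for the log-concave maximum likelihood estimator. It holds for any joint density of the data, needs no moment conditions, and has a remainder of the same order as in the correctly specified model. In particular, for every $d\ge4$ and $n\ge d+1$, the supremum squared Hellinger risk of this estimator lies between two universal multiples of $\min\{1,d\,n^{-2/(d+1)}\}$.
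\end{abstract}

\section{Introduction}
\label{Sec:Intro}

A density on $\R^d$ is log-concave if its logarithm is a concave function with values in $[-\infty,\infty)$. The class $\mathcal{F}_d$ of upper semi-continuous, log-concave densities contains the Gaussian densities and the uniform densities on convex bodies. It is infinite-dimensional, yet it admits a maximum likelihood estimator $\hat f_n$ that requires no tuning. This estimator has been used in clustering \citep{CSS2010}, regression \citep{DSS2011} and independent component analysis \citep{SY2012}, and it can be approximated in polynomial time \citep{ADSSV2019}. See \citet{S2025} for a survey.

When the data are an independent sample from a member of $\mathcal{F}_d$, the dependence of the risk on the sample size $n$ is well understood. \citet{KS2016} proved minimax lower bounds in squared Hellinger distance of order $n^{-4/5}$ for $d=1$ and $n^{-2/(d+1)}$ for $d\ge2$. They also showed that $\hat f_n$ attains these rates when $d\le3$, with an additional factor of $\log n$ when $d=2,3$; see also \citet{DW2016}. For $d\ge4$, following work of \citet{CDSS2018}, \citet{KDR2019} obtained the upper bound $C(d)n^{-2/(d+1)}\log n$ with an unspecified constant $C(d)$; a related bound is due to \citet{H2021}.

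In applications, however, log-concavity is an approximation, and here the theory is much weaker. \citet{DSS2011} showed that $\hat f_n$ converges to the log-concave projection of the sampling distribution. \citet{BS2021} bounded the rate of this convergence under a moment condition, but their bound is never better than $n^{-1/(2d)}$. The only earlier risk bound under misspecification that they identify, due to \citet{KGS2018}, concerns univariate densities that are nearly log-affine. It is therefore natural to ask whether the rates of \citet{KS2016} survive when the model holds only approximately, and whether any model for the data is needed at all.

In this paper, we answer both questions by studying individual sequences. A forecaster sees points $x_1,\ldots,x_n\in\R^d$ one at a time, and announces a density for each point before it is revealed. Its regret is the amount by which its total log-likelihood falls short of that of the best log-concave density chosen in hindsight. Nothing is assumed about the points. Let $\mathcal{R}_{n,d}$ denote the minimax regret when the competing densities are nearly isotropic, and let
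\begin{equation}
\label{Eq:Rates}
r_{n,d}:=\left\{\begin{array}{ll} n^{-4/5} & \mbox{if $d=1$}\\ n^{-2/3}\log n & \mbox{if $d=2$}\\ n^{-1/2}\log n & \mbox{if $d=3$}\\ d\,n^{-2/(d+1)} & \mbox{if $d\ge4$.}\end{array}\right.
\end{equation}
Our main result, Theorem~\ref{Thm:Regret} in Section~\ref{Sec:Upper}, is that there are universal constants $C$ and $C_0$ such that
\begin{equation}
\label{Eq:Main}
\mathcal{R}_{n,d}\le Cn\,r_{n,d}\qquad\mbox{for all $d\in\mathbb{N}$ and $n\ge C_0^d$.}
\end{equation}
Theorem~\ref{Thm:Lower} in Section~\ref{Sec:Lower} gives a lower bound that matches~\eqref{Eq:Main} in both $n$ and $d$, apart from the logarithms when $d=2,3$. Thus, in each fixed dimension, the regret per observation on the worst sequence has essentially the order of the minimax risk in the correctly specified model. In Section~\ref{Sec:Env}, we show that competing with the whole of $\mathcal{F}_d$ costs only an additional term that is logarithmic in the location and scale of the competitor.

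Our second purpose is to draw out the consequences for maximum likelihood. Theorem~\ref{Thm:MLE} bounds the risk of $\hat f_n$ when the data have an arbitrary joint density. For an independent sample from any density $f_0$ on $\R^d$, it yields
\begin{equation}
\label{Eq:Oracle}
\E\, h^2(\hat f_n,f_0)\le 4\inf_{f\in\mathcal{F}_d}\KL(f_0,f)+Cr_{n,d},
\end{equation}
where $h$ and $\KL$ denote Hellinger distance and Kullback--Leibler divergence. The published upper bounds described above are recovered when $f_0\in\mathcal{F}_d$. For $d\ge4$, the bound~\eqref{Eq:Oracle} improves on them and cannot itself be improved: the number of observations that $\hat f_n$ needs to achieve a small supremum risk $\epsilon$ lies between $(cd/\epsilon)^{(d+1)/2}$ and $(Cd/\epsilon)^{(d+1)/2}$, where $c>0$ is universal. We also construct an estimator that satisfies an oracle inequality in Kullback--Leibler loss with leading constant one. No estimator with values in $\mathcal{F}_d$ can do this, even when $d=1$.

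Three limitations should be noted. When $d=2,3$, we rely on the entropy bounds of \citet{KS2016}, and a factor of $\log n$ separates our upper and lower bounds. Our forecaster, unlike $\hat f_n$, is not computationally efficient. Finally, we show that the factor $d$ in~\eqref{Eq:Rates} is necessary for the regret and for $\hat f_n$, but we make no such claim for general estimators in the correctly specified model.

Proofs and auxiliary results are collected in the Appendix. We close this section with some related work on prediction. The study of minimax regret under logarithmic loss goes back to \citet{Sh1987}. General upper bounds have been given by \citet{OH1999}, \citet{CL2001}, \citet{BFR2020} and \citet{JPR2025}. They use covering numbers in supremum-type distances, which are infinite in our problem because a log-concave density may jump to zero across an unknown surface. \citet{GM2019} relate regret to Rademacher complexity for bounded losses, and \citet{M2023} characterises it in Gaussian location models. Under shape constraints, \citet{HWR2026} consider monotone densities that are bounded away from zero and infinity, and \citet{GRR2023} use sequential prediction to test for log-concavity.

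\section{Minimax regret and lower bounds}
\label{Sec:Lower}

We write $|A|$ for the Lebesgue measure of $A\subseteq\R^d$, and $\bar B_d(x,r)$ for a closed Euclidean ball. For non-negative functions $f$ and $g$, let $h^2(f,g):=\int(f^{1/2}-g^{1/2})^2$. For densities, let $\KL(f,g):=\int f\log(f/g)$, and recall that $h^2\le\min(\KL,2)$. Throughout, $c$ and $C$ denote positive universal constants whose values may change from line to line, and $C_0$ is a fixed, sufficiently large universal constant.

For $f\in\mathcal{F}_d$, let $\mu_f$ and $\Sigma_f$ denote its mean and covariance matrix, and define
\[
\mathcal{G}_d:=\bigl\{f\in\mathcal{F}_d:\|\mu_f\|\le1\ \text{and}\ 1/2\le\lambda_{\min}(\Sigma_f)\le\lambda_{\max}(\Sigma_f)\le3/2\bigr\}.
\]
A \emph{forecaster} is a Borel probability density $p$ on $(\R^d)^n$. Its $t$th forecast is the conditional density $p_t$ of $x_t$ given $x_1,\ldots,x_{t-1}$, so its total log-likelihood on $\bx=(x_1,\ldots,x_n)$ is $\log p(\bx)$. Writing $f^{\otimes n}(\bx):=\prod_{t=1}^nf(x_t)$, we define the \emph{minimax regret}
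\[
\mathcal{R}_{n,d}:=\inf_p\ \sup_{\bx\in(\R^d)^n}\ \sup_{f\in\mathcal{G}_d}\ \log\frac{f^{\otimes n}(\bx)}{p(\bx)}.
\]
Some restriction on location and scale is needed for this quantity to be finite, but none is placed on $\bx$.

Whenever the convex hull of the data is $d$-dimensional, the likelihood has a unique maximiser $\hat f_n$ over $\mathcal{F}_d$. It is supported on this convex hull and is affine equivariant \citep[][Theorem~2.2 and Remark~2.4]{DSS2011}. We write $\E_f$ for expectation under independent sampling from $f$. Let $\underline r_{n,1}:=n^{-4/5}$, and let $\underline r_{n,d}:=d\,n^{-2/(d+1)}$ for $d\ge2$.

\begin{thm}
\label{Thm:Lower}
\begin{enumerate}[(a)]
\item For every $d\in\mathbb{N}$ and $n\ge d+1$,
\[
\sup_{f\in\mathcal{F}_d}\E_f\KL(\hat f_n,f)\ge c\,\underline r_{n,d}\quad\text{and}\quad\sup_{f\in\mathcal{F}_d}\E_fh^2(\hat f_n,f)\ge c\min(1,\underline r_{n,d}).
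\]
\item For every $d\in\mathbb{N}$ and $n\ge C_0^d$, we have $\mathcal{R}_{n,d}\ge c\,n\,\underline r_{n,d}$.
\end{enumerate}
\end{thm}

For $d\ge2$, part~(a) is a non-asymptotic version of a classical estimate for the volume missed by a random polytope in a ball. \citet{KDR2019} pointed out the relevance of this estimate, and suggested that it gives the right dependence on $d$ for the empirical process indexed by convex sets. Part~(b) follows because, as we show next, a small regret forces $\hat f_n$ to have a small risk.

\section{Integrable envelopes and affine position}
\label{Sec:Env}

\citet{KS2016} obtained an exponential envelope for $\mathcal{G}_d$ by a compactness argument. We need a version with explicit constants, although very crude ones will do.

\begin{lemma}
\label{Lemma:Env}
There is a universal constant $C\ge1$ such that, with $\Lambda:=Cd^2$, every $f\in\mathcal{G}_d$ satisfies
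\[
f(x)\le F(x):=\exp\bigl(\Lambda-e^{-\Lambda}\|x\|\bigr)\qquad\text{for all $x\in\R^d$.}
\]
\end{lemma}

In particular, $\mathcal{R}_{n,d}$ is finite. To pass from $\mathcal{G}_d$ to $\mathcal{F}_d$, we measure the distance of $f$ from isotropic position by
\[
\kappa(f):=\log\bigl\{e+\|\mu_f\|+\lambda_{\max}(\Sigma_f)+1/\lambda_{\min}(\Sigma_f)\bigr\}.
\]

\begin{prop}
\label{Prop:Transfer}
There is a universal constant $C_1$ with the following properties.
\begin{enumerate}[(a)]
\item For every $n,d\in\mathbb{N}$, there is a forecaster $p$ such that, for all $\bx$ and all $f\in\mathcal{F}_d$,
\[
\log\frac{f^{\otimes n}(\bx)}{p(\bx)}\le\mathcal{R}_{n,d}+C_1d^3\kappa(f).
\]
\item For every $n>C_1d^3$ and $f\in\mathcal{F}_d$, there is a positive probability density $p^f$ on $(\R^d)^n$ such that, for all data $\bx$ with a $d$-dimensional convex hull,
\[
(n-C_1d^3)\,\KL(\hat f_n,f)\le\mathcal{R}_{n,d}+C_1d^6+\log\frac{p^f(\bx)}{f^{\otimes n}(\bx)}.
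\]
\end{enumerate}
\end{prop}

Part~(b) is a deterministic inequality, so it can be averaged over any distribution of the data. The idea of converting code lengths into risk bounds is familiar from minimum description length estimation \citep{BC1991,Z2006,GM2019}. In our setting no penalty is needed in the estimator, because the empirical log-likelihood ratio of $\hat f_n$ to $f$ always dominates $\KL(\hat f_n,f)$.

\section{Bracketing bounds, regret and global rates of convergence of the log-concave maximum likelihood estimator}
\label{Sec:Upper}

For $0<\rho_0\le\rho$, let $\mathcal{K}(\rho_0,\rho)$ denote the class of convex bodies in $\bar B_d(0,\rho)$ that contain a ball of radius $\rho_0$. For a non-empty family $v$ of such bodies, let $L_v$ be their intersection and let $U_v$ be the closed convex hull of their union.

\begin{thm}
\label{Thm:Brackets}
Let $d\ge2$. There are finite partitions $\mathcal{T}_0,\mathcal{T}_1,\ldots$ of $\mathcal{K}(\rho_0,\rho)$, each refining the previous one, such that:
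\begin{enumerate}[(i)]
\item $\log\#\mathcal{T}_0\le C^d\log(e\rho/\rho_0)$, and each cell of $\mathcal{T}_j$ contains at most $\exp\bigl(C^d2^{j(d-1)/2}\bigr)$ cells of $\mathcal{T}_{j+1}$;
\item $|U_v|\le(1+2^{-j})^d|L_v|$ for every $v\in\mathcal{T}_j$.
\end{enumerate}
\end{thm}

The exponent $(d-1)/2$ is that of \citet{B1976}. What matters for us is that the constant is only exponential in $d$, since it will be raised to the power $2/(d+1)$. We deduce the theorem from the economical coverings of \citet{AFM2024}.

We use these brackets to solve a sequential version of the excess mass problem of \citet{P1995}. A \emph{strategy} $w$ specifies integrable functions $w_t:\R^d\to[0,1]$ for $t=1,\ldots,n$, where $w_t$ may depend on $x_1,\ldots,x_{t-1}$. Its \emph{gain} at level $\lambda>0$ is
\[
G_\lambda(w):=\sum_{t=1}^n\Bigl\{w_t(x_t)-\lambda\int_{\R^d}w_t\Bigr\}.
\]

\begin{prop}
\label{Prop:Excess}
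Let $d\ge4$, $\lambda>0$ and $\eta\in\{1,1/2,1/4,\ldots\}$. There is a strategy $w$, vanishing outside $\bar B_d(0,\rho)$, such that for every $\bx$ and every $K\in\mathcal{K}(\rho_0,\rho)\cup\{\emptyset\}$ with $\lambda|K|\le2$,
\[
G_\lambda(w)\ge\sum_{t=1}^n\one_K(x_t)-n\lambda(1+\eta)^d|K|-\mathcal{E}(\eta),
\]
where $\mathcal{E}(\eta):=C^d\bigl\{n^{1/2}\eta^{-(d-3)/4}+\eta^{-(d-1)/2}+n^{1/2}\log(e\rho/\rho_0)\bigr\}$.
\end{prop}

The strategy runs exponential weights at each node of the tree of brackets, as in the algorithmic chaining of \citet{GG2015} and \citet{CGGG2017}. For random data, chaining works because few points fall in the thin shell $U_v\setminus L_v$. An arbitrary sequence, on the other hand, may lie entirely within this shell. We overcome this by adding the upper bracket $U_v$ to the experts at node $v$. This expert never misses a point that another expert at the node could capture, so its loss is governed by the volume of the shell, whatever the data. A bound for small losses then takes the place of Bernstein's inequality.

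We can now state our main result.

\begin{thm}
\label{Thm:Regret}
For every $d\in\mathbb{N}$ and $n\ge C_0^d$, we have $\mathcal{R}_{n,d}\le Cn\,r_{n,d}$.
\end{thm}

For $d\ge4$, we run a strategy $w_\lambda$ from Proposition~\ref{Prop:Excess} at each level $\lambda$, and forecast with a density proportional to $\exp\{\int w_{\lambda,t}(x)\,d\lambda/\lambda\}$. The regret is then essentially bounded by the integral over $\lambda$ of the regrets in the excess mass problems. Decompositions into level sets were used for independent data by \citet{CDSS2018}, \citet{KDR2019} and \citet{H2021}. This part of the proof uses only the envelope $F$ and the convexity of level sets, so the same bound holds for the larger class of upper semi-continuous, quasi-concave densities bounded by $F$. For $d\le3$, we instead localise the problem with Hellinger brackets and apply a concentration inequality within each bracket, in the manner of \citet{OH1999}.

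The next theorem gives the consequence for the maximum likelihood estimator.

\begin{thm}
\label{Thm:MLE}
Let $n\ge C_0^d$, and let $\bX=(X_1,\ldots,X_n)$ have an arbitrary density $q$ on $(\R^d)^n$. Let $f\in\mathcal{F}_d$ and $D:=n^{-1}\KL(q,f^{\otimes n})$. Then
\[
\E\,\KL(\hat f_n,f)\le D+Cr_{n,d}(1+D).
\]
Moreover, for every $s>0$, with probability at least $1-e^{-s}$,
\[
\KL(\hat f_n,f)\le Cr_{n,d}+\frac2n\Bigl\{s+\log\frac{q(\bX)}{f^{\otimes n}(\bX)}\Bigr\}_+.
\]
\end{thm}

The observations need be neither independent nor identically distributed. For instance, if a sample from $f$ is conditioned on any event of probability at least $e^{-nr_{n,d}}$, then $D\le r_{n,d}$ and the order of the bound is unchanged.

\begin{corollary}
\label{Cor:MLE}
Let $n\ge d+1$.
\begin{enumerate}[(a)]
\item The oracle inequality~\eqref{Eq:Oracle} holds for an independent sample from any density $f_0$ on $\R^d$.
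\item If $d\ge4$, then
\[
c\min\{1,d\,n^{-2/(d+1)}\}\le\sup_{f\in\mathcal{F}_d}\E_fh^2(\hat f_n,f)\le C\min\{1,d\,n^{-2/(d+1)}\}.
\]
\end{enumerate}
\end{corollary}

The loss $\KL(f_0,\hat f_n)$ is typically infinite, because $\hat f_n$ vanishes outside the convex hull of the data. Averaging our forecasts over time, as in \citet{YB1999}, gives an estimator that performs well in this loss.

\begin{corollary}
\label{Cor:KL}
\begin{enumerate}[(a)]
\item For $n\ge C_0^d$, there is an estimator $\tilde f_n$ such that, for every density $f_0$ on $\R^d$,
\[
\E_{f_0}\KL(f_0,\tilde f_n)\le\inf_{f\in\mathcal{F}_d}\Bigl\{\KL(f_0,f)+\frac{Cd^3\kappa(f)}{n}\Bigr\}+Cr_{n,d}.
\]
\item For every $n$ and every estimator $\tilde f_n$ with values in $\mathcal{F}_1$, there are a density $f_0$ on $\R$ and $f\in\mathcal{F}_1$, with $\kappa(f)\le C$ and $\KL(f_0,f)<\infty$, such that $\E_{f_0}\KL(f_0,\tilde f_n)\ge\KL(f_0,f)+c$.
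\end{enumerate}
\end{corollary}

Thus, to predict almost as well as the best log-concave density, one must in general leave the class. The example behind part~(b) is a variant of one of \citet{BS2021}.

\section{Appendix}

\subsection{Proofs from Section~\ref{Sec:Lower}}

\begin{proof}[Proof of Theorem~\ref{Thm:Lower}]
(a) For $d=1$, this follows from the minimax lower bound of \citet[][Theorem~1]{KS2016}. For $d\ge2$, let $f$ be uniform on $B:=\bar B_d(0,1)$, let $P_n$ be the convex hull of the sample, and let $V:=|P_n|/|B|$. Since $\hat f_n$ is supported on $P_n$, we have $\KL(\hat f_n,f)\ge-\log V$ and $h^2(\hat f_n,f)\ge1-V$.

Set $\tau:=(nd)^{-2/(d+1)}/4$, and suppose that $1-\tau\le\|x\|^2\le1$. If $x\in P_n$, then some observation lies in the cap $\{y\in B:x^Ty\ge\|x\|^2\}$. This cap is contained in a cylinder of radius $\tau^{1/2}$ and height $\tau$. The $(d-1)$-dimensional unit ball has volume at most $d|B|$, so
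\[
\mathbb{P}(x\in P_n)\le nd\,\tau^{(d+1)/2}=2^{-(d+1)}.
\]
Let $y:=d\tau/2\le d/8$. Since $(1-\tau)^{d/2}\le e^{-y}$, we obtain
\[
\E V\le e^{-y}+2^{-(d+1)}(1-e^{-y})\le e^{-y}+2^{-d}(1-e^{-y/2})\le e^{-y/2},
\]
where the last step uses $2^{-d}\le e^{-y/2}$. As $y\ge d\,n^{-2/(d+1)}/16$, both claims follow, the first by Jensen's inequality.

(b) We use Proposition~\ref{Prop:Transfer}(b), whose proof below does not depend on the present theorem. Since $\E_f\log(p^f/f^{\otimes n})\le0$, it gives
\[
\mathcal{R}_{n,d}\ge(n-C_1d^3)\sup_{f\in\mathcal{F}_d}\E_f\KL(\hat f_n,f)-C_1d^6.
\]
Now $n\underline r_{n,d}\ge n^{1/5}\ge C_0^{d/5}$, so the result follows from (a) when $C_0$ is large enough.
\end{proof}

\subsection{Proofs from Section~\ref{Sec:Env}}

\begin{proof}[Proof of Lemma~\ref{Lemma:Env}]
By an affine change of variables, which affects only the value of $C$, we may assume that $\mu_f=0$ and $\Sigma_f=I$. Then $f\ge a:=2^{-8d}$ on $B:=\bar B_d(0,1/9)$ \citep[][Theorem~5.14]{LV2007}. For any $x$, log-concavity gives $f\ge\{af(x)\}^{1/2}$ on $(x+B)/2$. Hence $\{af(x)\}^{1/2}2^{-d}|B|\le1$, and so $\log f\le Cd^2$ everywhere.

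The convex set $\{f\ge a/e\}$ contains $B$ and has volume at most $e/a$. If it contains $x$, then it contains a cone of height $\|x\|$ whose base is a $(d-1)$-dimensional ball of radius $1/9$. It therefore lies in the open ball of radius $\rho_*:=e^{Cd^2}$ about the origin. Thus $\log f(x)\le\log f(0)-1$ when $\|x\|=\rho_*$, and by concavity $\log f(x)\le\log f(0)-\|x\|/\rho_*$ when $\|x\|\ge\rho_*$. Together, the two bounds give the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Transfer}]
(a) Let $p^0$ be a forecaster whose regret with respect to $\mathcal{G}_d$ is at most $\mathcal{R}_{n,d}+1$. For $k\in\mathbb{N}$, let $\mathcal{A}_k$ be the set of invertible maps $x\mapsto Ax+b$ whose coefficients are integer multiples of $e^{-k}/(100d)$ and are at most $2e^k$ in absolute value. Then $\log\#\mathcal{A}_k\le Cd^3k$. For $T\in\mathcal{A}_k$, let $p^{T}$ be the density obtained from $p^0$ by applying $T$ to each of the $n$ points, and set
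\[
p:=\sum_{k=1}^\infty\frac{2^{-k}}{\#\mathcal{A}_k}\sum_{T\in\mathcal{A}_k}p^T.
\]
Given $f\in\mathcal{F}_d$, take $k:=\lceil\kappa(f)\rceil$, and obtain $(A,b)$ by rounding the entries of $(\Sigma_f^{1/2},\mu_f)$. Then $\|\Sigma_f^{-1/2}A-I\|_{\mathrm{op}}\le1/100$ and $\|A^{-1}(\mu_f-b)\|\le1$. Hence $f$ is the image of a member of $\mathcal{G}_d$ under the corresponding $T\in\mathcal{A}_k$. It follows that $\log(f^{\otimes n}/p^T)\le\mathcal{R}_{n,d}+1$, which proves (a). Note that $p$ is positive everywhere, since we may take $f$ to be Gaussian.

(b) By affine equivariance, we may assume that $\mu_f=0$ and $\Sigma_f=I$. We take $p^f:=p$. We claim that
\begin{equation}
\label{Eq:Kappa}
\kappa(g)\le C\,\KL(g,f)+Cd^3\qquad\text{for all $g\in\mathcal{F}_d$.}
\end{equation}
To see this, let $m:=e+\int\|x\|g(x)\,dx$. Then $\|\mu_g\|\le m$. Moreover, $\lambda_{\max}(\Sigma_g)\le Cm^2$, because the first two absolute moments of a univariate log-concave density are comparable \citep[][Theorem~5.22]{LV2007}. The entropy of $g$ is at most $\frac12\log\det(2\pi e\Sigma_g)$, so Lemma~\ref{Lemma:Env} gives
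\begin{align*}
\KL(g,f)&\ge-\tfrac12\log\det(2\pi e\Sigma_g)-\Lambda+e^{-\Lambda}(m-e)\\
&\ge\tfrac12\log_+\{1/\lambda_{\min}(\Sigma_g)\}-Cd\log m+e^{-\Lambda}m-\Lambda-e.
\end{align*}
Now $e^{-\Lambda}m\ge\beta\log m-\beta\log(\beta e^\Lambda)$ for every $\beta>0$. Taking $\beta:=Cd+1$ yields~\eqref{Eq:Kappa}.

We may assume that $f^{\otimes n}(\bx)>0$. By Lemma~\ref{Lemma:DSS}, applied to the empirical distribution, $\KL(\hat f_n,f)$ is finite and
\[
n\,\KL(\hat f_n,f)\le\log\frac{\hat f_n^{\otimes n}(\bx)}{f^{\otimes n}(\bx)}\le\mathcal{R}_{n,d}+Cd^3\kappa(\hat f_n)+\log\frac{p(\bx)}{f^{\otimes n}(\bx)},
\]
where the second inequality is (a). The result now follows from~\eqref{Eq:Kappa}.
\end{proof}

\subsection{Proofs from Section~\ref{Sec:Upper}}

\begin{proof}[Proof of Theorem~\ref{Thm:Brackets}]
We construct partitions such that each $v\in\mathcal{T}_j$ has a centre $z$, inherited from its ancestor in $\mathcal{T}_0$, for which
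\begin{equation}
\label{Eq:Ratio}
K'-z\subseteq(1+2^{-j})(K-z)\qquad\text{for all $K,K'\in v$.}
\end{equation}
This gives $U_v-z\subseteq(1+2^{-j})(L_v-z)$, and hence (ii).

\emph{The first partition}: Let $\zeta:=\rho_0/(100d)$, and fix a $\zeta$-net $\mathcal{N}$ of $\bar B_d(0,\rho)$ with at most $(3\rho/\zeta)^d$ points. Let $K\in\mathcal{K}(\rho_0,\rho)$ have centroid $c_K$. The standard inclusion $c_K-K\subseteq d(K-c_K)$ implies that $\bar B_d(c_K,100\zeta)\subseteq K$. The symmetric body $S:=(K-c_K)\cap(c_K-K)$ satisfies $|S|\ge2^{-d}|K|$ \citep{MP2000}. Choose a maximal set $V\subseteq K$ such that the sets $x+S/16$, for $x\in V$, have disjoint interiors. These sets lie in a translate of $\frac{17}{16}K$, so $\#V\le34^d$. By maximality, $K\subseteq V+S/8$.

Round $c_K$ to a nearest point $z\in\mathcal{N}$, and round each point of $V$ in the same way to obtain $V'\subseteq\mathcal{N}$. For a unit vector $\theta$ and a bounded set $A$, write $s_A:=\sup_{x\in A}\theta^T(x-z)$. Then $s_K\ge99\zeta$ and $s_V\le s_K\le s_V+(s_K+\zeta)/8$. It follows that $\frac34s_K\le s_{V'}\le\frac54s_K$. Two bodies with the same pair $(z,V')$ therefore satisfy~\eqref{Eq:Ratio} with $j=0$. We let $\mathcal{T}_0$ be the partition determined by this pair, so that
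\[
\log\#\mathcal{T}_0\le(34^d+1)\log\#\mathcal{N}\le C^d\log(e\rho/\rho_0).
\]
We also note that $2z-c_K\in K$, so that
\begin{equation}
\label{Eq:Centre}
K-c_K\subseteq2(K-z).
\end{equation}

\emph{The refinement step}: Suppose that $v\in\mathcal{T}_j$ satisfies~\eqref{Eq:Ratio}. Write $\eta:=2^{-j}$, translate so that $z=0$, and fix $K_0\in v$. Apply Theorem~\ref{Thm:AFM} to $K_0$ with $\epsilon=\eta/2$, use~\eqref{Eq:Centre}, and then scale by $1+\eta$. This gives at most $C^d\eta^{-(d-1)/2}$ sets $y_i+M_i$, with each $M_i$ an origin-symmetric convex body, that cover $(1+\eta)K_0$. Moreover, for every $K\in v$,
\[
y_i+2M_i\subseteq(1+\eta)^2K_0\subseteq(1+\eta)^3K\subseteq(1+7\eta)K.
\]
By the usual volume argument, $y_i+M_i$ can be covered by at most $57^d$ translates of $M_i/28$. We can thus split it into at most $57^d$ pieces $Q$, each with $Q-Q\subseteq M_i/14$.

Suppose that $K\in v$ meets a piece $Q$ at a point $x$, and let $x'\in Q$. Then $x+14(x'-x)\in y_i+2M_i$, so
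\[
x'=\tfrac{13}{14}x+\tfrac1{14}\{x+14(x'-x)\}\in(1+\eta/2)K.
\]
The pieces cover every member of $v$. Hence, if $K,K'\in v$ meet exactly the same pieces, then $K'\subseteq(1+\eta/2)K$. We partition $v$ according to the collection of pieces that a body meets. This produces at most $\exp(C^d\eta^{-(d-1)/2})$ cells, each satisfying~\eqref{Eq:Ratio} with $j+1$ in place of $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Excess}]
Write $\eta=2^{-J}$, and regard $\mathcal{T}_0,\ldots,\mathcal{T}_J$ from Theorem~\ref{Thm:Brackets} as a forest. Discard each $v\in\mathcal{T}_0$ with $\lambda|L_v|>2$, together with its descendants. No body with $\lambda|K|\le2$ is discarded. Each remaining cell $v\in\mathcal{T}_j$ satisfies $\lambda|U_v|\le2^{d+1}$. Since $(1+y)^d\le1+2^dy$ for $y\in[0,1]$, it also satisfies
\[
\lambda|U_v\setminus L_v|\le2^{2d+1-j}.
\]

Working upwards from the leaves, we define strategies $w^v$ with $\one_{L_v}\le w_t^v\le\one_{U_v}$. For $v\in\mathcal{T}_J$, let $w_t^v:=\one_{U_v}$. For $v\in\mathcal{T}_j$ with $j<J$, take as experts the strategies of the children of $v$, together with the constant strategy $\one_{U_v}$. All of these lie between $\one_{L_v}$ and $\one_{U_v}$. In round $t$, assign to an expert $w$ the loss
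\[
\ell_t(w):=\one_{U_v}(x_t)-w_t(x_t)+\lambda\int(w_t-\one_{L_v})\ \in[0,b],\qquad b:=1+2^{d+1}.
\]
This loss is affine in $w_t$, and $\sum_t\ell_t(w)+G_\lambda(w)$ does not depend on $w$. For every $\bx$, the total loss of the expert $\one_{U_v}$ is $n\lambda|U_v\setminus L_v|\le2^{2d+1-j}n$. Let $w^v$ be the weighted average of the experts given by Lemma~\ref{Lemma:Hedge}. Then, for each child $v'$ of $v$,
\begin{equation}
\label{Eq:Link}
G_\lambda(w^{v'})-G_\lambda(w^v)\le C^d\bigl\{n^{1/2}2^{j(d-3)/4}+2^{j(d-1)/2}\bigr\}.
\end{equation}

Finally, we combine the zero strategy with the strategies $w^v$ of the remaining cells $v\in\mathcal{T}_0$. For this we apply Lemma~\ref{Lemma:Hedge} to the losses $1-w_t(x_t)+\lambda\int w_t\in[0,b]$, noting that the zero strategy has total loss $n$. The gain of the resulting strategy falls short of that of each expert by at most $C^dn^{1/2}\log(e\rho/\rho_0)$. This settles the case $K=\emptyset$.

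For $K\ne\emptyset$, we sum~\eqref{Eq:Link} along the path to the leaf $v\in\mathcal{T}_J$ containing $K$. Both series are geometric with ratio at least $2^{1/4}$, because $d\ge4$. The proof is completed by observing that
\[
G_\lambda(w^v)=\sum_{t=1}^n\one_{U_v}(x_t)-n\lambda|U_v|\ge\sum_{t=1}^n\one_K(x_t)-n\lambda(1+\eta)^d|K|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Regret}]
\emph{The case $d\ge4$}: With $\Lambda$ and $F$ as in Lemma~\ref{Lemma:Env}, set
\[
\rho:=ne^{3\Lambda},\quad B:=\bar B_d(0,\rho),\quad\lambda_0:=\frac1{n|B|},\quad\lambda_1:=e^\Lambda,\quad\rho_0:=\frac{\lambda_0}{d\,2^d\lambda_1}.
\]
Direct calculation shows that $F(x)<\lambda_0$ for $\|x\|\ge\rho/2$, and that $\int_{B^c}F\le1/n$. Moreover, $\log(\lambda_1/\lambda_0)$ and $\log(e\rho/\rho_0)$ are at most $Cd^3\log n$. Let $I:=\int F^{1/2}$ and $\lambda_*:=(2^{d+2}I)^{-2}$, so that $\log(\lambda_1/\lambda_*)\le Cd^3$.

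Fix $\eta_*\in\{1,1/2,1/4,\ldots\}$, to be chosen later. For $\lambda\in[\lambda_0,\lambda_1]$, let $\eta_\lambda$ be the largest element of $\{1,1/2,1/4,\ldots\}$ that does not exceed $\eta_*\max\{1,(\lambda_*/\lambda)^{1/4}\}$. Let $w_\lambda$ be the strategy of Proposition~\ref{Prop:Excess} with $\eta=\eta_\lambda$; by its construction, it is jointly measurable in $\lambda$ and the data. Define
\[
g_t(x):=\left\{\begin{array}{ll}\lambda_0\exp\bigl\{\int_{\lambda_0}^{\lambda_1}w_{\lambda,t}(x)\,d\lambda/\lambda\bigr\} & \mbox{if $x\in B$}\\ F(x) & \mbox{if $x\notin B$.}\end{array}\right.
\]
Our forecasts are $p_t:=g_t/\int g_t$.

We first bound the normalising constant. For fixed $x\in B$, the function $\gamma(u):=\lambda_0\exp\{\int_{\lambda_0}^uw_{\lambda,t}(x)\,d\lambda/\lambda\}$ satisfies $\gamma(u)\le u$. Thus $\gamma'(u)=\gamma(u)w_{u,t}(x)/u\le w_{u,t}(x)$ for almost every $u$. Integrating, first over $u$ and then over $x$, we find that
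\[
\int g_t\le\frac2n+\int_{\lambda_0}^{\lambda_1}\int_{\R^d}w_{\lambda,t}(x)\,dx\,d\lambda.
\]
Since $\log y\le y-1$, and since the strategies vanish outside $B$, it follows that
\begin{equation}
\label{Eq:Forecast}
\log p(\bx)\ge n-2+\sum_{t:x_t\in B}\log\lambda_0+\sum_{t:x_t\notin B}\log F(x_t)+\int_{\lambda_0}^{\lambda_1}G_\lambda(w_\lambda)\,\frac{d\lambda}\lambda.
\end{equation}

Now fix $f\in\mathcal{G}_d$. Let $a:=(1+\eta_*)^d$ and $K_\lambda:=\{x:f(x)\ge a\lambda\}$. For $\lambda\ge\lambda_0$, this is a compact, convex subset of $\bar B_d(0,\rho/2)$ with $\lambda|K_\lambda|\le1$. If it is non-empty, then $K_\lambda+\bar B_d(0,\rho_0)\in\mathcal{K}(\rho_0,\rho)$. By Steiner's formula and the monotonicity of intrinsic volumes, this enlargement increases the volume by at most
\[
|\bar B_d(0,\rho/2+\rho_0)|-|\bar B_d(0,\rho/2)|\le d|B|\rho_0=\frac1{n2^d\lambda_1}.
\]
Applying Proposition~\ref{Prop:Excess} to the enlarged set, or to $\emptyset$, we obtain
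\begin{equation}
\label{Eq:Level}
G_\lambda(w_\lambda)\ge\sum_{t=1}^n\one_{K_\lambda}(x_t)-n\lambda(1+\eta_\lambda)^d|K_\lambda|-\frac\lambda{\lambda_1}-\mathcal{E}(\eta_\lambda).
\end{equation}

We integrate the terms of~\eqref{Eq:Level} with respect to $d\lambda/\lambda$. For the first, since $f\le\lambda_1$, we have for $x\in B$ that
\[
\log\lambda_0+\int_{\lambda_0}^{\lambda_1}\one_{K_\lambda}(x)\,\frac{d\lambda}\lambda\ge\log\frac{f(x)}a.
\]
For the second, we use $\int_0^\infty|K_\lambda|\,d\lambda=1/a$ and $|K_\lambda|\le I\lambda^{-1/2}$. Since $\eta_\lambda=\eta_*$ for $\lambda\ge\lambda_*$, and $(1+\eta_\lambda)^d\le a+2^d\eta_\lambda$ for all $\lambda$,
\[
\int_{\lambda_0}^{\lambda_1}(1+\eta_\lambda)^d|K_\lambda|\,d\lambda\le1+2^d\eta_*I\int_0^{\lambda_*}\Bigl(\frac{\lambda_*}\lambda\Bigr)^{1/4}\lambda^{-1/2}\,d\lambda=1+\eta_*.
\]
The third term contributes at most 1. For the fourth, note that for any $\beta\ge1/4$,
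\[
\eta_\lambda^{-\beta}\le1+2^\beta\eta_*^{-\beta}\min\bigl\{1,(\lambda/\lambda_*)^{1/16}\bigr\}.
\]
Hence there is a universal constant $C_2\ge1$, not depending on $\eta_*$, such that
\[
\int_{\lambda_0}^{\lambda_1}\mathcal{E}(\eta_\lambda)\,\frac{d\lambda}\lambda\le C_2^d\bigl\{n^{1/2}\eta_*^{-(d-3)/4}+\eta_*^{-(d-1)/2}+n^{1/2}\log^2n\bigr\}.
\]
We substitute these bounds into~\eqref{Eq:Forecast}, and use $f\le F$ and $\log a\le d\eta_*$. Writing $\nu:=n\eta_*^{(d+1)/2}$, we conclude that
\[
\log\frac{f^{\otimes n}(\bx)}{p(\bx)}\le(d+1)n\eta_*+3+C_2^dn\eta_*(\nu^{-1/2}+\nu^{-1})+C_2^dn^{1/2}\log^2n.
\]

Finally, let $\eta_*$ be the smallest element of $\{1,1/2,1/4,\ldots\}$ for which $\nu\ge C_2^{2d}$. This is possible when $C_0\ge C_2^2$, and then $\eta_*\le2C_2^4n^{-2/(d+1)}$. The third term above is at most $2n\eta_*$. If $C_0$ is large enough, the last term is at most $n^{3/5}\le n^{(d-1)/(d+1)}$. The regret is therefore at most $Cd\,n^{(d-1)/(d+1)}$.

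\emph{The case $d\le3$}: Let $\delta:=r_{n,d}^{1/2}\le1$, and let $\varphi_d$ be as in Theorem~\ref{Thm:KS}. In each of the three dimensions, a direct calculation gives
\begin{equation}
\label{Eq:Integral}
\varphi_d(\delta)\le Cn\delta^2\quad\text{and}\quad\int_0^\delta\varphi_d^{1/2}\bigl(\max(u,\delta^2)\bigr)\,du\le Cn^{1/2}\delta^2.
\end{equation}
Let $J$ be the smallest integer with $2^{-J}\delta\le\delta^2$. Take a Hellinger bracketing set for $\mathcal{G}_d$ at each scale $2^{-j}\delta$, for $j=0,\ldots,J$, and intersect the brackets successively. This gives nested partitions of $\mathcal{G}_d$, the $j$th having at most $\exp\{C\varphi_d(2^{-j}\delta)\}$ cells. Each of these cells lies in a bracket of Hellinger size at most $2^{-j}\delta$, which is contained in the bracket of its parent.

Fix a cell of the coarsest partition. Let $g$ be its upper bracket, and let $g_1,\ldots,g_m$ be the upper brackets of its descendants in the finest partition. Define the density $\pi:=g/\int g$, and on $\{g>0\}$ let
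\[
\psi_k:=2\{(g_k/\pi)^{1/2}-1\}\ge\log(g_k/\pi).
\]
We have $1\le(\int g)^{1/2}\le1+\delta$ and $(\int g_k)^{1/2}\le1+\delta^2$. Together with $g_k\le g$ and Cauchy--Schwarz, these give
\[
|\psi_k|\le2,\qquad\int\psi_k\pi\le2\delta^2,\qquad\int\psi_k^2\pi=4h^2(g_k,\pi)\le16\delta^2.
\]
The $j$th partition provides $L_2(\pi)$-brackets of size $2^{1-j}\delta$ for $\{\psi_1,\ldots,\psi_m\}$, and $m$ brackets suffice at every scale. By Lemma~\ref{Lemma:MGF} with $\sigma=4\delta$, and by~\eqref{Eq:Integral},
\[
\int\max_{k\le m}g_k^{\otimes n}(\bx)\,d\bx\le\E_\pi\exp\Bigl\{\max_{k\le m}\sum_{t=1}^n\psi_k(X_t)\Bigr\}\le e^{Cn\delta^2}.
\]
Summing over the cells of the coarsest partition gives a Borel function that dominates $f^{\otimes n}$ for every $f\in\mathcal{G}_d$, and whose integral is at most $e^{Cn\delta^2}$. After normalisation, it is a forecaster with regret at most $Cn\delta^2$.
\end{proof}

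\begin{proof}[Proof of Theorem~\ref{Thm:MLE}]
Since $\bX$ has a density, $\hat f_n$ exists almost surely. For $C_0$ large enough, we have $n\ge2C_1d^3$ and $d^6\le nr_{n,d}$. By Proposition~\ref{Prop:Transfer}(b) and Theorem~\ref{Thm:Regret},
\[
(n-C_1d^3)\,\KL(\hat f_n,f)\le Cnr_{n,d}+\log\frac{p^f(\bX)}{q(\bX)}+\log\frac{q(\bX)}{f^{\otimes n}(\bX)}.
\]
Now $\E\{p^f(\bX)/q(\bX)\}\le1$. The middle term on the right therefore has non-positive expectation, and exceeds $s$ with probability at most $e^{-s}$. The last term has expectation $nD$. Both claims follow, since $n/(n-C_1d^3)\le\min(2,1+2C_1r_{n,d})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:MLE}]
(a) Fix $f\in\mathcal{F}_d$ and let $D:=\KL(f_0,f)$. If $n<C_0^d$, then $r_{n,d}\ge c$. In this case, or if $D\ge1/2$, the bound $\E\,h^2(\hat f_n,f_0)\le4D+Cr_{n,d}$ holds because $h^2\le2$. Otherwise, Theorem~\ref{Thm:MLE} with $q=f_0^{\otimes n}$ gives
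\[
\E\,h^2(\hat f_n,f_0)\le2\E\,\KL(\hat f_n,f)+2\KL(f_0,f)\le4D+Cr_{n,d}.
\]

(b) Combine (a) with Theorem~\ref{Thm:Lower}(a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:KL}]
(a) Let $p$ be the forecaster of Proposition~\ref{Prop:Transfer}(a) for sequences of length $n+1$, and let $\tilde f_n:=(n+1)^{-1}\sum_{t=1}^{n+1}p_t(\cdot\,|X_1,\ldots,X_{t-1})$. By convexity and the chain rule, for every $f\in\mathcal{F}_d$,
\[
\E_{f_0}\KL(f_0,\tilde f_n)\le\frac{\KL(f_0^{\otimes(n+1)},p)}{n+1}\le\KL(f_0,f)+\frac{\mathcal{R}_{n+1,d}+C_1d^3\kappa(f)}{n+1}.
\]
The result follows from Theorem~\ref{Thm:Regret}.

(b) Let $g_1:=\one_{[0,1]}$ and $g_2:=(1-\frac1{2n})\one_{[0,1]}+\frac1{2n}\one_{[n,n+1]}$, and let $f_1=g_1$ and $f_2$ be their log-concave projections. The density $f_2$ is supported on $[0,\infty)$ and has mean 1 \citep[][Remark~2.3]{DSS2011}. Its variance is bounded above and below by universal multiples of $\{\int|x-1|g_2(x)\,dx\}^2$ \citep[][Section~4.1.1]{BS2021}, so $\kappa(f_2)\le C$. A univariate log-concave density gives mass at least $1/e$ to the right of its mean \citep{LV2007}, so $h^2(f_1,f_2)\ge1/e$.

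By Lemma~\ref{Lemma:DSS}, $\KL(g_i,\tilde f_n)-\KL(g_i,f_i)\ge h^2(f_i,\tilde f_n)$ for $i=1,2$. The two lower bounds have sum at least $1/(2e)$, and the total variation distance between $g_1^{\otimes n}$ and $g_2^{\otimes n}$ is at most $1/2$. Hence $\max_i\E_{g_i}h^2(f_i,\tilde f_n)\ge1/(8e)$.
\end{proof}

\subsection{Auxiliary results}

\subsubsection{An auxiliary result for the proof of Proposition~\ref{Prop:Transfer}}

\begin{lemma}[\citet{DSS2011}, Theorem~2.2 and Remark~2.3]
\label{Lemma:DSS}
Let $P$ be a distribution on $\R^d$ that has a finite first moment and is not supported on a hyperplane. Then $f\mapsto\int\log f\,dP$ has a unique maximiser $f^*$ over $\mathcal{F}_d$, called the log-concave projection of $P$. Moreover, $\KL(f^*,f)\le\int\log(f^*/f)\,dP$ for every $f\in\mathcal{F}_d$.
\end{lemma}

\subsubsection{An auxiliary result for the proof of Theorem~\ref{Thm:Brackets}}

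The following is the main covering theorem of \citet{AFM2024}, specialised to expansion factor 2 and to dilation about the centroid.

\begin{thm}[\citet{AFM2024}]
\label{Thm:AFM}
Let $K\subseteq\R^d$ be a convex body with centroid $c_K$, and let $\epsilon\in(0,1]$. Then $K$ can be covered by at most $C^d\epsilon^{-(d-1)/2}$ sets $y_i+M_i$, where each $M_i$ is an origin-symmetric convex body and $y_i+2M_i\subseteq K+\epsilon(K-c_K)$.
\end{thm}

\subsubsection{Auxiliary results for the proofs of Proposition~\ref{Prop:Excess} and Theorem~\ref{Thm:Regret}}

The first result is due to \citet{FS1997}; we include its short proof.

\begin{lemma}
\label{Lemma:Hedge}
Suppose that $m$ experts incur losses $\ell_{t,i}\in[0,b]$ in rounds $t=1,\ldots,n$, and that $\ell^*:=\min_i\sum_t\ell_{t,i}$ is known in advance to be at most $\bar\ell>0$. Then there are probability weights $\alpha_{t,i}$, depending only on the losses before round $t$, such that
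\[
\hat\ell:=\sum_{t=1}^n\sum_{i=1}^m\alpha_{t,i}\ell_{t,i}\le\ell^*+3(\bar\ell\,b\log m)^{1/2}+3b\log m.
\]
\end{lemma}

\begin{proof}
We may assume that $m\ge2$. For $\gamma\in(0,1]$, take $\alpha_{t,i}$ proportional to $\exp(-\gamma\sum_{s<t}\ell_{s,i}/b)$. Since $e^{-\gamma y}\le1-(1-e^{-\gamma})y$ for $y\in[0,1]$, the sum of the unnormalised weights after round $n$ is at most $m\exp\{-(1-e^{-\gamma})\hat\ell/b\}$. It is also at least $e^{-\gamma\ell^*/b}$. As $\gamma/(1-e^{-\gamma})\le1+\gamma$, we obtain $\hat\ell\le\ell^*+\gamma\bar\ell+2b(\log m)/\gamma$. Now set $\gamma:=\min\{1,(b\log m/\bar\ell)^{1/2}\}$.
\end{proof}

Let $N_{[]}(u,\mathcal{G},\cdot)$ denote the smallest number of brackets of size at most $u$, in the indicated distance, that cover a class $\mathcal{G}$. \citet{KS2016} state the next theorem for a class defined like $\mathcal{G}_d$, but with eigenvalues in $[1-\eta_d,1+\eta_d]$ for some $\eta_d\in(0,1)$. Finitely many affine images of their class cover $\mathcal{G}_d$, and $h$ is affine invariant, so it applies in the following form.

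\begin{thm}[\citet{KS2016}]
\label{Thm:KS}
Let $\varphi_1(u):=u^{-1/2}$, $\varphi_2(u):=u^{-1}\log^{3/2}(e/u)$ and $\varphi_3(u):=u^{-2}$. Then $\log N_{[]}(u,\mathcal{G}_d,h)\le C\varphi_d(u)$ for $d\le3$ and $u\in(0,1]$.
\end{thm}

\begin{lemma}
\label{Lemma:MGF}
Let $X_1,\ldots,X_n$ be independent with density $\pi$. Let $\Psi$ be a finite class of functions with $|\psi|\le2$ and $\int\psi^2\pi\le\sigma^2$ for each $\psi\in\Psi$. Define
\[
Z:=\max_{\psi\in\Psi}\sum_{t=1}^n\Bigl\{\psi(X_t)-\int\psi\pi\Bigr\},\qquad\mathcal{J}:=\int_0^{2\sigma}\bigl\{1+\log N_{[]}\bigl(u,\Psi,L_2(\pi)\bigr)\bigr\}^{1/2}\,du.
\]
Then $\log\E e^Z\le C(n\sigma^2+\mathcal{J}^2/\sigma^2)$.
\end{lemma}

\begin{proof}
By \citet[][Lemma~3.4.2]{VW1996},
\[
\E Z\le C(n^{1/2}\mathcal{J}+\mathcal{J}^2/\sigma^2)\le C(n\sigma^2+\mathcal{J}^2/\sigma^2).
\]
The centred functions are bounded by 4, so the inequality of \citet{B2002}, applied to $Z/4$, gives $\log\E e^{Z-\E Z}\le(e^4-5)(n\sigma^2/16+\E Z/2)$.
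\end{proof}

\end{document}
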